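# The spectral form factor of Wigner matrices up to and beyond the Heisenberg time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine $\mathbb E|\operatorname{Tr}e^{itH}|^2$, with polynomially small relative error, for real symmetric and complex Hermitian generalized Wigner matrices at all times $N^{\mathfrak a}\le t\le N^{1+c}$. This proves the slope–dip–ramp–plateau prediction for these ensembles. The asymptotics were previously known for $t\ll N^{5/11}$, a range that ends before the ramp begins. No smoothness of the entry distribution and no moment matching is assumed.

## 1. Introduction

Let $H$ be an $N\times N$ real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) matrix. Its *coordinates* $h_p$ are $H_{ii}$, $\operatorname{Re}H_{ij}$ and, if $\beta=2$, $\operatorname{Im}H_{ij}$, where $i<j$. We call $H$ a *generalized Wigner matrix* if:

- the coordinates are independent and centered;
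- $\mathbb Eh_p^2\ge 1/(CN)$, and $\mathbb E|h_p|^k\le C_kN^{-k/2}$ for every $k$;
- $\sum_j\mathbb E|H_{ij}|^2$ does not depend on $i$ and equals $1+O(1/N)$.

Examples are the GOE, the GUE and symmetric matrices with random entries $\pm N^{-1/2}$.

Let $\rho(u)=\frac1{2\pi}\sqrt{(4-u^2)_+}$ and $\hat\rho(t)=\int e^{itu}\rho(u)\,du=J_1(2t)/t$. The form factors of the two sine processes are
$$k_2(r)=\min(r,1),\qquad k_1(r)=2\min(r,1)-r\log\frac{2r+1}{\max(1,2r-1)} .$$
Put
$$\sigma_t(u)=N\rho(u)\,k_\beta\Big(\frac{t}{2\pi N\rho(u)}\Big),\qquad \Sigma(t)=\int_{-2}^2\sigma_t(u)\,du\asymp\min(t,N).$$

**Theorem 1.** For every $\mathfrak a>0$ there is $c>0$ such that, for any generalized Wigner matrix, all large $N$ and all $N^{\mathfrak a}\le t\le N^{1+c}$,
$$\big|\mathbb E\operatorname{Tr}e^{itH}-N\hat\rho(t)\big|\le N^{-c}\Sigma(t)^{1/2},\qquad \big|\operatorname{Var}\operatorname{Tr}e^{itH}-\Sigma(t)\big|\le N^{-c}\Sigma(t).$$
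In particular,
$$\mathbb E|\operatorname{Tr}e^{itH}|^2=\big(1+O(N^{-c})\big)\Big(\frac{N^2J_1(2t)^2}{t^2}+\Sigma(t)\Big).$$

The first term is the slope, and the two terms cross at the dip $t\asymp N^{1/2}$. The ramp is $\Sigma(t)\sim 4t/(\pi\beta)$ for $t\ll N$, and the plateau is $\Sigma(t)\sim N$ for $t\gg N$. The theorem also gives the whole crossover at the Heisenberg scale $t\asymp N$. We do not treat the distribution of $|\operatorname{Tr}e^{itH}|^2$, or times beyond $N^{1+c}$.

**Previous results.**

- For the GUE there is an exact identity of Brézin and Hikami [BH], whose scaling limits were analyzed by Forrester [F].
- For Wigner matrices, Cipolloni, Erdős and Schröder [CES] proved the asymptotics of $\mathbb E|\operatorname{Tr}e^{itH}|^2$ for $t\ll N^{5/11}$. To my knowledge this is the best known range. They note that the rigorous picture is incomplete even for the GOE, and explain why neither local laws nor sine-kernel universality give the ramp or the plateau.
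- In the bulk, He and Knowles [HK] expanded the mesoscopic two-point function. Landon and Sosoe [LS] proved $\operatorname{Var}\operatorname{Tr}f(H)\le C\|f\|_{H^{1/2+\epsilon}}^2$ for bulk-supported $f$ and smooth entry laws. This bounds a bulk-filtered variance by $t^{1+o(1)}$, but gives no asymptotics.

The new content of Theorem 1 is the range $N^{5/11}\le t\le N^{1+c}$, which contains the dip, the ramp, the crossover and the beginning of the plateau. Variance profiles are also allowed.

**Method.** The difficulty is that $\operatorname{Tr}e^{itH}$ has square-root cancellation, which local laws do not see. At $t\asymp N$ the usual comparison arguments therefore lose powers of $N$.

We overcome this with an iterated comparison, written in a form that parallels an expansion of Landon [L]. He estimates a class of observables only *in expectation*. The class is closed under the cumulant expansion and each expansion gains a small power of $N$, so one can iterate until a crude bound suffices. In Section 6 we iterate over the class of all partial derivatives of the form factor. Related iterated comparisons appear in [KY, SX].

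To start the iteration we need Theorem 1 for finite-rank deformations of matrices with a small Gaussian component. Sections 4 and 5 prove it for Dyson Brownian motion from any initial condition that is rigid in $\ell^2$. We use the coupling and homogenization method of [BEYY, LSY]. Sharper homogenization estimates are known for Wigner initial data [B, LX]; we give a short proof of the version we need. Two further ideas come from [LS]: comparing covariances through the characteristic function of the homogenization shift, and running the dynamics twice to make that shift Gaussian.

## 2. Preliminaries

An event holds *w.o.p.* if it has probability $1-O(N^{-D})$ for every $D$. We write $\|\cdot\|$ for the Euclidean norm. We use two standard inputs, together with the GUE and GOE correlation functions recalled in Section 3.

**(I) Rigidity and delocalization** [EYY2, EKYY]. Let $\lambda_j$ and $\mathbf u_j$ be the ordered eigenvalues and unit eigenvectors of a generalized Wigner matrix. Let $\bar\gamma_j$ be the $j/N$-quantile of $\rho$. For every $\xi>0$, w.o.p. and for all $j$ and $E$,
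$$|\lambda_j-\bar\gamma_j|\le \frac{N^{\xi-2/3}}{\min(j,N+1-j)^{1/3}},\quad \Big|\#\{\lambda_j\le E\}-N\!\int_{-\infty}^E\!\rho\Big|\le N^\xi,\quad \|\mathbf u_j\|_\infty^2\le N^{\xi-1}.$$
This is uniform over matrices with the same constants. In the cited papers the row sums equal $1$; rescaling by $1+O(1/N)$ is harmless.

**(II) Dyson Brownian motion** (DBM; see [AGZ, §4.3]). The system
$$dx_j=\sqrt{\tfrac{2}{\beta N}}\,dB_j+b_j(x)\,ds,\qquad b_j(x)=\frac1N\sum_{k\ne j}\frac1{x_j-x_k}-\frac{x_j}2,$$
has a unique ordered strong solution, with no collisions for $s>0$. It has the law of the eigenvalue process of the matrix Ornstein–Uhlenbeck flow. If $x(0)$ is the spectrum of $H_0$, then $x(s)$ is distributed as the spectrum of $e^{-s/2}H_0+\sqrt{1-e^{-s}}\,\Gamma$. Here $\Gamma$ is an independent GOE or GUE matrix with density proportional to $e^{-\beta N\operatorname{Tr}\Gamma^2/4}$. Its spectrum, denoted $\mu$, is stationary.

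**Hermite functions.** The functions
$$\psi_n(x)=(N/2\pi)^{1/4}(n!)^{-1/2}\mathrm{He}_n(\sqrt Nx)\,e^{-Nx^2/4}$$
are orthonormal. The function $\psi=\psi_N$ satisfies
$$\psi''+q\psi=0,\quad q=N^2(1-x^2/4)+N/2,\qquad \psi_{N-1}=\psi'/N+x\psi/2. \tag{2.1}$$
Its zeros $\gamma_1<\dots<\gamma_N$ lie in $(-2,2)$, and the Hermite equation gives $b(\gamma)=0$. Put $\kappa_x=2-|x|$. On $[-2,2]$ define Prüfer variables by $\psi=Aq^{-1/4}\sin\theta$ and $\psi'=Aq^{1/4}\cos\theta$.

**Lemma 2.** We have $\gamma_{j+1}-\gamma_j\ge1/N$ and $\#\{\gamma_j\le E\}=N\int_{-\infty}^E\rho+O(\log N)$. If $\kappa_x\ge N^{-2/3}$ and $n\in\{N-1,N\}$, then
$$A(x)^2=\frac N\pi+O(\kappa_x^{-3/2}),\quad |\psi_n(x)|\lesssim\kappa_x^{-1/4},\quad|\psi'(x)|\lesssim N\kappa_x^{1/4},\quad\Big|\int_0^x\psi_n\Big|\lesssim\frac{\kappa_x^{-3/4}}N .$$

*Proof.* The spacing bound is Sturm's comparison theorem. With $p=q'/4q$,
$$\theta'=\sqrt q+p\sin2\theta,\qquad(\log A)'=-p\cos2\theta .$$
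Since $|p|\lesssim(\kappa_x+1/N)^{-1}$ and $\sqrt q=\pi N\rho+O(\kappa_x^{-1/2})$, the first equation gives the zero count.

In the second equation, write $\cos2\theta=q^{-1/2}\big(\tfrac12(\sin2\theta)'-p\sin2\theta\cos2\theta\big)$ and integrate by parts. This gives $\log (A(x)/A(0))=O(N^{-1}\kappa_x^{-3/2})$. With $B_m=\binom{2m}m4^{-m}$ we have $\psi_{2m}(0)=(-1)^m(N/2\pi)^{1/4}B_m^{1/2}$. Stirling's formula and (2.1) then give $A(0)^2=N/\pi+O(1)$. The pointwise bounds follow.

For the last bound, integrate $\psi=-\psi''/q$ by parts. For $\psi_{N-1}$, use (2.1) and one more integration by parts. ∎

By (I) and Lemma 2, $\|\lambda-\gamma\|\le N^{\xi-1/2}$ w.o.p. for every $\xi>0$.

For an ordered $x\in\mathbb R^N$, define a complex measure $Y_x$ on $[-2,2]$ by
$$Y_x(g)=\sum_je^{itx_j}g(\gamma_j)-N\int e^{itu}g(u)\rho(u)\,du .$$
Thus $Y_\lambda(1)=\operatorname{Tr}e^{itH}-N\hat\rho(t)$.

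## 3. The Gaussian ensembles

**Proposition 3.** There is an absolute constant $c_G\in(0,1/2)$ such that, for $N^{\mathfrak a}\le t\le N^{1.1}$ and $\|g\|_{C^1}\le1$,
$$\mathbb EY_\mu(g)=O(t^{1/2-c_G}),\qquad \mathbb E|Y_\mu(g)|^2=\int|g|^2\sigma_t+O(t^{1-c_G}).$$

*Proof.* Let $\kappa_0=t^{-3/5}\ge N^{-2/3}$ and $I=\{\kappa_x\ge\kappa_0\}$. Let $\kappa_1=t^{-c_1}$, where $c_1$ is a small absolute constant.

**Removing the edges.** Take a cutoff $\chi$ that is supported in $\{\kappa_x\ge2\kappa_0\}$, equals $1$ on $\{\kappa_x\ge3\kappa_0\}$, and has $|\chi'|\lesssim1/\kappa_0$. Extend $g$ to $\mathbb R$ with bounded $C^1$ norm, and put $f=e^{itx}g\chi$.

By (I), replacing $g(\gamma_j)$ by $g(\mu_j)$ costs $O(N^\xi)$ w.o.p. The function $e^{itx}g(1-\chi)$ has variation $O(N^\xi t^{2/5})$ on $|x|\le 2+N^{\xi-2/3}$. The counting bound in (I) therefore gives
$$Y_\mu(g)=\sum_jf(\mu_j)-N\int f\rho+O(N^{2\xi}t^{2/5})$$
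w.o.p., and hence in $L^2$. It suffices to find the mean and variance of $\sum_j f(\mu_j)$.

**Kernel estimates.** By the Christoffel–Darboux formula and (2.1), the kernel $K=\sum_{n<N}\psi_n\otimes\psi_n$ equals
$$K(x,y)=\frac{\psi(x)\psi_{N-1}(y)-\psi_{N-1}(x)\psi(y)}{x-y}=\frac{\psi(x)\psi'(y)-\psi'(x)\psi(y)}{N(x-y)}-\frac{\psi(x)\psi(y)}2. \tag{3.1}$$
On $I$, Lemma 2 gives
$$K(x,x)=A^2\sqrt q/N-\psi^2/2=N\rho(x)+O(1/\kappa_x). \tag{3.2}$$
In particular $|K|\lesssim N$ on $I^2$, by Cauchy–Schwarz. We also have
$$(\kappa_x/\kappa_y)^{1/4}+(\kappa_y/\kappa_x)^{1/4}\le2+|x-y|^{1/2}(\kappa_x\kappa_y)^{-1/4}.$$
Hence, on $I^2$,
$$|K(x,y)|\lesssim\min\Big(N,\frac1{|x-y|}\Big)+\frac{(\kappa_x\kappa_y)^{-1/4}}{|x-y|^{1/2}},\qquad\int_I|K(x,y)|\,dx\lesssim\kappa_y^{-1/4}\log N. \tag{3.3}$$

Let $\Theta(x)=\pi N\int_0^x\rho$. On $\{\kappa_x\ge\kappa_1/2\}$, the functions $\log q$ and $\theta-\Theta$ have Lipschitz constants $O(1/\kappa_1)$. Inserting the Prüfer variables in (3.1) gives, for $\kappa_x,\kappa_y\ge\kappa_1/2$,
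$$K(x,y)=\frac{\sin(\Theta(x)-\Theta(y))}{\pi(x-y)}+O(\kappa_1^{-C}). \tag{3.4}$$

**The GUE.** The eigenvalues are determinantal with kernel $K$ [M, Ch. 6]. By (3.2) the mean is $N\int f\rho+O(\log N)$. The variance is
$$V_2=\int|f|^2K(x,x)-\iint f(x)\overline{f(y)}K(x,y)^2=\tfrac12\iint|f(x)-f(y)|^2K(x,y)^2 .$$
We estimate the last integral using $|f(x)-f(y)|\lesssim\min(1,t|x-y|)$. Put $\ell=t^{-9/10}$.

If $f(x)\ne0$ and $y\notin I$, then $|x-y|\ge\kappa_x/2$. By (3.1) and $\|\psi_n\|_{L^2}=1$, the complement of $I^2$ contributes $O(\kappa_0^{-3/2})=O(t^{9/10})$. By (3.3), the part of $I^2$ where $|x-y|\ge\ell$ or $\kappa_y\le\kappa_1$ contributes $O(\ell^{-1}+t\kappa_1+\log^2N)$.

In the remaining region substitute $r=(\Theta(x)-\Theta(y))/(\pi N\rho(y))$. Both $r/(x-y)$ and $dr/dx$ are $1+O(|x-y|/\kappa_1)$. By (3.4),
$$(f(x)-f(y))K(x,y)=e^{ity}g(y)(e^{itr}-1)\frac{\sin(\pi N\rho(y)r)}{\pi r}+O(t^{1/10}\kappa_1^{-C}).$$
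The error has $L^2$ norm $O(1)$ on this region. Finally,
$$\frac12\int_{\mathbb R}|e^{itr}-1|^2\,\frac{\sin^2(\pi N\rho r)}{\pi^2r^2}\,dr=\min\Big(\frac t{2\pi},N\rho\Big),$$
and restoring the full ranges of $r$ and $y$ costs $O(\ell^{-1}+t\kappa_1)$. So $V_2=\int|g|^2\min(t/2\pi,N\rho)+O(t^{1-c_1})$, as claimed.

**The GOE.** Let $I_n=\int_{\mathbb R}\psi_n$, and define
$$\Psi(y)=\tfrac12\int\operatorname{sgn}(y-z)\psi(z)\,dz+\mathbf 1_{N\text{ odd}}\frac2{NI_{N-1}},\qquad R(x,y)=\frac N2\psi_{N-1}(x)\Psi(y),$$
$$S=K+R,\qquad J(x,y)=\int_y^xS(z,y)\,dz-\tfrac12\operatorname{sgn}(x-y).$$
The classical formulas [M, Ch. 7] state that $J$ is antisymmetric, that the one-point function is $S(x,x)$, and that the two-point function is
$$S(x,x)S(y,y)-S(x,y)S(y,x)-\partial_yS(x,y)\,J(x,y).$$

We first show that $\Psi(0)=O(1/N)$. For even $N$ we have $\Psi(0)=0$. For odd $N$, the relation $\psi_n'=\frac{\sqrt N}2(\sqrt n\,\psi_{n-1}-\sqrt{n+1}\,\psi_{n+1})$ gives $I_{2m}=I_0B_m^{1/2}$ and
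$$\Psi=\frac2{NI_{N-1}}\Big(1-\sum_{n<N}I_n\psi_n\Big).$$
Here $I_{N-1}\asymp N^{-1/2}$. By the alternating series bound,
$$\sum_{n<N}I_n\psi_n(0)=\sqrt2\sum_{2m<N}(-1)^mB_m=1+O(N^{-1/2}).$$
So $\Psi(0)=O(1/N)$. Lemma 2 now gives $|R(x,y)|\lesssim\kappa_x^{-1/4}\kappa_y^{-3/4}$ on $I^2$. The mean is therefore again $N\int f\rho+O(\log N)$.

By antisymmetry, $\partial_yJ(x,y)=-S(y,x)+\delta(x-y)$. After an integration by parts in $y$, the variance equals
$$2\Big[\int|f|^2S(x,x)-\iint f(x)\overline{f(y)}S(x,y)S(y,x)\Big]+\iint f(x)\overline{f'(y)}\,S(x,y)J(x,y). \tag{3.5}$$
By (3.3) and the bound on $R$, the bracket is $V_2+O(\kappa_0^{-1/4}\log^2N)$.

Consider the last integral, in which $|f'|\lesssim t$. On $I^2$, Lemma 2 gives $|\int_y^xR(z,y)\,dz|\lesssim N^{-1}\kappa_0^{-3/2}\le1$. Together with (3.3) and antisymmetry, this yields
$$|J(x,y)|\lesssim\min(\kappa_x^{-1/4},\kappa_y^{-1/4})\log N .$$
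So the region $\min(\kappa_x,\kappa_y)\le\kappa_1$ contributes $O(t\kappa_1^{1/4}\log^2N)$ in absolute value.

Now suppose $\kappa_y\ge\kappa_1$ and $\kappa_x\ge\kappa_1/2$. Put
$$v=N\rho(y)(x-y),\qquad \mathsf s(v)=\frac{\sin\pi v}{\pi v},\qquad \mathsf j(v)=\int_0^v\mathsf s-\tfrac12\operatorname{sgn}v=O\Big(\frac1{1+|v|}\Big).$$
For $|x-y|\le N^{-3/4}$, (3.4) gives
$$S=N\rho(y)\mathsf s(v)+O(\kappa_1^{-C}N^{1/4}),\qquad J=\mathsf j(v)+O(\kappa_1^{-C}N^{-1/2}).$$
In this range, also $f(x)\overline{f'(y)}=-ite^{it(x-y)}|g(y)|^2+O(1+tN^{-3/4})$.

For $|x-y|>N^{-3/4}$, integrate $S(\cdot,y)$ from $y\pm N^{-3/4}$ to $x$. The first form of (3.1), the last bound of Lemma 2 and the second mean value theorem give $J=O(\kappa_1^{-C}N^{-1/4})$.

Therefore, up to an error $O(t^{1-c_1/5})$, the last term of (3.5) is
$$-it\int_{-2}^2|g(y)|^2\int_{\mathbb R} e^{2\pi irv}\,\mathsf s(v)\mathsf j(v)\,dv\,dy,\qquad r=\frac t{2\pi N\rho(y)} .$$
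The Fourier transforms of $\mathsf s$ and $\mathsf j$ are $\mathbf 1_{|k|\le1/2}$ and $-\mathbf 1_{|k|>1/2}/(2\pi ik)$. So the inner integral equals $\frac1{2\pi i}\log\frac{2r+1}{\max(1,2r-1)}$. Adding $2V_2$ produces $k_1$. ∎

## 4. Homogenization of Dyson Brownian motion

Fix a small $\varepsilon>0$. We write $O_*(A)$ for a quantity bounded by $N^{C\varepsilon}A$ for large $N$, where **$C$ does not depend on $\varepsilon$**. Let $\mathcal G_k$ be the set of ordered $x$ with $\|x-\gamma\|\le3^kN^{\varepsilon-1/2}$.

For $j<k$ write $x_{jk}=x_k-x_j$. For strictly ordered $x,z$ and any vector $v$,
$$\langle v,b(x)-b(z)\rangle=\frac1N\sum_{j<k}v_{jk}\Big(\frac1{x_{jk}}-\frac1{z_{jk}}\Big)-\frac12\langle v,x-z\rangle. \tag{4.1}$$
Taking $v=x-z$ shows that the distance between two DBMs with the same noise is nonincreasing. In particular, by continuity, we may assume that initial conditions have distinct coordinates.

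The stationary DBM satisfies $\sup_{s\le N^\varepsilon}\|\mu(s)-\gamma\|\le N^{\varepsilon/2-1/2}$ w.o.p. This follows from (I) on a polynomially fine time grid and the Hoffman–Wielandt inequality between grid points. By coupling with it, a DBM started in $\mathcal G_k$ stays inside $\mathcal G_{k+1}$ up to time $N^\varepsilon$ w.o.p. Its moments are also polynomially bounded.

Coordinates of points of $\mathcal G_2$ lie in $\hat I=[-2-N^{-2/5},2+N^{-2/5}]$. For $x\in\mathcal G_2$ put $\nu_x=\sum_j\delta_{x_j}-N\rho$. Lemma 2 and Cauchy–Schwarz give
$$\int f\,d\nu_x=O_*\big(\sup\nolimits_{\hat I}|f'|\big). \tag{4.2}$$

For $n\ge1$, define Chebyshev polynomials by
$$e_n(2\cos\alpha)=\frac{\sin n\alpha}{\sin\alpha},\qquad E_n(2\cos\alpha)=\frac2n\cos n\alpha .$$
The $e_n$ are orthonormal in $L^2(\rho)$, and $E_n'=e_n$. By the inequalities of Markov and Chebyshev, $\sup_{\hat I}|e_n^{(k)}|\le C_kn^{2k+1}$ for $n\le N^{1/5}$.

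Let $f[u,v]$ denote the divided difference. With $e_0=0$, we have $\int e_n[u,v]\rho(v)\,dv=e_{n-1}(u)$ and $ue_n=e_{n+1}+e_{n-1}$. Hence
$$\mathcal Te_n=\frac n2E_n,\qquad\text{where}\quad \mathcal Tf(u)=\frac u2f(u)-\int f[u,v]\rho(v)\,dv. \tag{4.3}$$
Define the modes $a_n$ and the Gaussian variables $\zeta_n$ by
$$a_n(x)=\sum_je_n(\gamma_j)(x_j-\gamma_j),\qquad\zeta_n(s)=\sqrt{\tfrac2{\beta N}}\sum_je_n(\gamma_j)\int_0^se^{-n(s-r)/2}\,dB_j(r).$$
On $\mathcal G_2$ we have $a_n=O_*(n)$.

**Lemma 4.** Let $x(0)=x\in\mathcal G_1$, $n\le N^{1/5}$ and $s\le N^\varepsilon$. Then, with the error measured in $L^2$,
$$a_n(x(s))=e^{-ns/2}a_n(x)+m_n(s)+\zeta_n(s)+O_*(n^7/N).$$
Here $m_n(s)=O_*(n^3)$ is deterministic and does not depend on $x$.

*Proof.* Stop the process on leaving $\mathcal G_2$. The exceptional event is negligible, because every term in the statement has a polynomially bounded fourth moment.

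Let $p_n(x)=\int E_n\,d\nu_x$. By Itô's formula, the drift of $p_n(x(s))$ is
$$\frac1{2N}\sum_{j,k}e_n[x_j,x_k]-\frac12\sum_jx_je_n(x_j)+\Big(\frac1\beta-\frac12\Big)\frac1N\sum_je_n'(x_j).$$
Substitute $\sum_j\delta_{x_j}=N\rho+\nu_x$ in the first two terms. The part of order $N$ vanishes. The part linear in $\nu_x$ is $-\frac n2p_n$, by (4.3). The quadratic part is $O_*(n^7/N)$, by two applications of (4.2). Thus
$$dp_n=\Big[-\frac n2p_n+\Big(\frac1\beta-\frac12\Big)\int e_n'\rho+O_*\Big(\frac{n^7}N\Big)\Big]ds+\sqrt{\tfrac2{\beta N}}\sum_je_n(x_j)\,dB_j .$$
Replacing $e_n(x_j)$ by $e_n(\gamma_j)$ changes the noise by a martingale whose quadratic variation has rate $O_*(n^6/N^2)$. Taylor's formula gives $p_n(x)=p_n(\gamma)+a_n(x)+O_*(n^3/N)$ on $\mathcal G_2$. Solving the linear equation proves the lemma. ∎

Set $s_2=N^{-\varepsilon}$ and $L=N^{2\varepsilon}$, and define
$$\phi_s^x=\frac1N\sum_{n\le L}e^{-ns/2}a_n(x)\,e_n,\qquad\phi^x=\phi^x_{s_2}.$$
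Let $y(s)$ be the DBM started at $\gamma$.

**Proposition 5.** If $x(0)=x\in\mathcal G_1$ and $x(\cdot)$, $y(\cdot)$ have the same noise, then
$$\mathbb E\sum_j\big|x_j(s_2)-y_j(s_2)-\phi^x(\gamma_j)\big|^2=O_*(N^{-2-1/16}).$$

*Proof.* We work up to the first time $T$ at which either process leaves $\mathcal G_2$. Write $\phi=\phi_s^x$ and $M=\sup_s\|\phi\|_{C^3(\hat I)}=O_*(1/N)$. Put $z_j=y_j+\phi(y_j)$, which is increasing in $j$, and $w=x(s)-z$.

**The equation for $w$.** We have the identity
$$\frac1{z_j-z_k}=\frac1{(1+\phi'(y_j))(y_j-y_k)}+\frac{\phi[y_j,y_j,y_k]}{(1+\phi'(y_j))(1+\phi[y_j,y_k])} .$$
Summing over $k\neq j$ and using (4.2) gives
$$b_j(z)=\frac{b_j(y)}{1+\phi'(y_j)}-(\mathcal T\phi)'(y_j)+O_*(N^{-2}).$$
By (4.3), $\partial_s\phi=-(\mathcal T\phi)'$. So Itô's formula yields
$$dw_j=\big[b_j(x)-b_j(z)+\vartheta_jb_j(y)+O_*(N^{-2})\big]ds-\sqrt{\tfrac2{\beta N}}\,\phi'(y_j)\,dB_j,$$
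where $\vartheta_j=(1+\phi'(y_j))^{-1}-(1+\phi'(y_j))$. Note that $|\vartheta_j|\lesssim M$ and $|\vartheta_{jk}|\lesssim My_{jk}$.

**Energy estimate.** By (4.1),
$$\langle w,b(x)-b(z)\rangle=-\mathcal D-\tfrac12\|w\|^2,\qquad \mathcal D=\frac1N\sum_{j<k}\frac{w_{jk}^2}{x_{jk}z_{jk}}=\frac1N\sum_{j<k}\frac{\upsilon_{jk}^2}{1+\upsilon_{jk}},$$
where $\upsilon_{jk}:=w_{jk}/z_{jk}>-1$. Put $r_{jk}:=1-y_{jk}/\gamma_{jk}$. Since $\gamma_{jk}\ge(k-j)/N$,
$$\frac1N\sum_{j<k}r_{jk}^2\lesssim N\|y-\gamma\|^2=O_*(1),\qquad\max|r_{jk}|=O_*(N^{1/2}).$$
Using $b(\gamma)=0$ and (4.1),
$$\Big|\sum_jw_j\vartheta_jb_j(y)\Big|\le\frac{CM}N\sum_{j<k}\big(|\upsilon_{jk}|+|w_j|\big)|r_{jk}|+CM\|w\|\,\|y-\gamma\| .$$
For $\upsilon>-1$ and $0\le\lambda\le1/4$ one has $\lambda|\upsilon|\le\frac{\upsilon^2}{2(1+\upsilon)}+\lambda^2$. Apply this with $\lambda=CM|r_{jk}|$, and use Cauchy–Schwarz on the terms with $|w_j|$. The last display is then at most $\frac12\mathcal D+O_*(N^{-1})\|w\|+O_*(N^{-2})$.

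The Itô correction to $\|w\|^2$ is $O(M^2)$. Therefore
$$d\|w\|^2\le\big[-\mathcal D+O_*(N^{-2})\big]ds+d(\text{martingale}). \tag{4.4}$$

**Coercivity.** Let $\eta=N^{-1/16}$ and $\mathsf q=1-\eta$. For $u,v\in[-2,2]$, the Poisson kernel of the $e_n$ satisfies
$$0<P(u,v)=\sum_{n\ge1}\mathsf q^{n-1}e_n(u)e_n(v)=\frac{1-\mathsf q^2}{\mathsf q^2(u-v)^2+\eta^2((1+\mathsf q)^2-\mathsf quv)}\lesssim\frac\eta{(u-v)^2+\eta^4}.$$
Since $x_{jk}z_{jk}\lesssim\gamma_{jk}^2+\eta^4$, we get $\eta\mathcal D\gtrsim\frac1N\sum_{j<k}P(\gamma_j,\gamma_k)w_{jk}^2$. By (4.2),
$$\frac1N\sum_kP(\gamma_j,\gamma_k)=1+O_*(\eta^{-5}/N)\ge\tfrac12 .$$
Expanding the square gives
$$\eta\mathcal D\gtrsim\frac12\|w\|^2-\frac1N\sum_n\mathsf q^{n-1}\hat w_n^2,\qquad\hat w_n=\sum_je_n(\gamma_j)w_j. \tag{4.5}$$

**Low modes.** Let $s_2/2\le s\le s_2$ and $n\le N^{1/5}$. Lemma 4 gives, in $L^2$,
$$a_n(x(s))-a_n(y(s))=e^{-ns/2}a_n(x)+O_*(n^7/N).$$
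On $\{s<T\}$, (4.2) and orthonormality give
$$\sum_je_n(\gamma_j)\phi(y_j)=\mathbf 1_{n\le L}\,e^{-ns/2}a_n(x)+O_*(n^3/N).$$
For $n>L$ we have $e^{-ns/2}\le e^{-N^\varepsilon/4}$. Hence $\hat w_n\mathbf 1_{s<T}=O_*(n^7/N)$ in $L^2$. The terms with $n>N^{1/5}$ in (4.5) are superpolynomially small. So the last term of (4.5), restricted to $\{s<T\}$, has expectation $O_*(\eta^{-15}N^{-3})$.

Insert (4.5) into (4.4), multiply by $e^{cs/\eta}$ for a small constant $c$, and integrate up to $s_2\wedge T$. Times $s\le s_2/2$ contribute negligibly, because $s_2/\eta$ is a positive power of $N$. We obtain
$$\mathbb E\big[\|w(s_2)\|^2\mathbf 1_{T>s_2}\big]=O_*(\eta N^{-2}+\eta^{-15}N^{-3})=O_*(N^{-2-1/16}).$$
Replacing $\phi(y_j)$ by $\phi(\gamma_j)$ costs $O_*(N^{-3/2})$ in norm. The event $\{T\le s_2\}$ is negligible. ∎

## 5. The form factor of Dyson Brownian motion

Set
$$\delta=\varepsilon^2,\quad s_1=N^{-\delta},\quad s_*=s_1+s_2,\quad c_0=\min(1/32,\mathfrak ac_G),\quad\Delta=N^{-c_0}.$$

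**Proposition 6.** If $x(0)=x\in\mathcal G_0$ and $N^{\mathfrak a}\le t\le N^{1+\varepsilon}$, then
$$\mathbb EY_{x(s_*)}(1)=O_*(\Delta\sqrt t),\qquad\mathbb E|Y_{x(s_*)}(1)|^2=\Sigma(t)+O_*(\Delta t).$$

*Proof.* Let $Z=Y_{y(s_2)}$. For an initial condition $\mathbf v$, let $\mathbf v(\cdot)$ be the DBM started at $\mathbf v$ with the same noise as $y$. If $\mathbf v$ is random, this noise is independent of $\mathbf v$.

**Step 1: the initial condition enters through a phase.** For deterministic $\mathbf v\in\mathcal G_1$,
$$\big\|Y_{\mathbf v(s_2)}(g)-Z(ge^{it\phi^{\mathbf v}})\big\|_{L^2}=O_*(\Delta\sqrt t)\,\|g\|_{C^1}. \tag{5.1}$$
Indeed, by Proposition 5 the two sums over $j$ differ by $O_*(tN^{-1/2-1/32})\|g\|_\infty$. The two centerings differ by $N\int e^{itu}g(e^{it\phi^{\mathbf v}}-1)\rho$. This is $O_*(\|g\|_{C^1})$ after one integration by parts.

**Step 2: an a priori bound.** We claim that
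$$\|Z(g)\|_{L^2}=O_*(\sqrt t)\,\|g\|_{C^3}. \tag{5.2}$$
Take $\mathbf v=\mu$. On the event $\{\mu\in\mathcal G_1\}$, which is independent of $Z$, (5.1) compares $Z(g)$ with $Y_{\mu(s_2)}(ge^{-it\phi^\mu})$.

Extend $ge^{-it\phi^\mu}$ to a $2\pi$-periodic $C^3$ function. On this event its Fourier coefficients are bounded by the deterministic quantity $O_*(\|g\|_{C^3})(1+|k|)^{-3}$. Proposition 3 and stationarity give $\|Y_{\mu(s_2)}(e^{iku})\|_{L^2}\lesssim(1+|k|)\sqrt t$. Summing over $k$ proves (5.2).

**Step 3: two-point functionals.** For a random measure $Y$ and a function $G$ on $[-2,2]^2$, put
$$\mathcal C_Y(G)=\mathbb E\iint G\,dY\,d\overline Y .$$
For a random $\mathbf v$ that lies in $\mathcal G_1$ w.o.p., put
$$\Phi_{\mathbf v}(u,u')=\mathbb E\big[\mathbf 1_{\mathbf v\in\mathcal G_1}\,e^{it(\phi^{\mathbf v}(u)-\phi^{\mathbf v}(u'))}\big].$$
Then, for $\|G\|_{C^{10}}\le1$,
$$\mathcal C_Z(G)=O_*(t),\qquad\mathcal C_{Y_{\mathbf v(s_2)}}(G)=\mathcal C_Z(\Phi_{\mathbf v}G)+O_*(\Delta t), \tag{5.3}$$
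$$\mathcal C_{Y_\mu}(G)=\int G(u,u)\sigma_t(u)\,du+O(\Delta t). \tag{5.4}$$
For $G=e^{iku-ilu'}$, these estimates hold with an extra factor $(1+|k|)^3(1+|l|)^3$ in the errors. They follow from (5.1), (5.2), conditioning on $\mathbf v$, and the polarized form of Proposition 3. A general $G$ has a periodic extension with Fourier coefficients $O((1+|k|)^{-5}(1+|l|)^{-5})$, so we may sum over $k$ and $l$.

**Step 4: characteristic functions.** Let $\tau=t/N$ and $d_n=e_n(u)-e_n(u')$. Then
$$t\big(\phi^{\mathbf v}(u)-\phi^{\mathbf v}(u')\big)=\tau\sum_{n\le L}e^{-ns_2/2}a_n(\mathbf v)\,d_n .$$
For $n,n'\le L$, (4.2) gives
$$\operatorname{Cov}(\zeta_n(s),\zeta_{n'}(s))=\mathbf 1_{n=n'}\,\frac2\beta\,\frac{1-e^{-ns}}n+O_*(1/N).$$
Define
$$V=\frac{\tau^2}\beta\sum_{n\le L}\frac{e^{-ns_2}}n\,d_n^2,\qquad W=\frac{\tau^2}\beta\sum_{n\le L}\frac{e^{-n(s_1+s_2)}}n\,d_n^2 .$$
Apply Lemma 4 to $x(s_1)$. Apply it also to $\mu(N^\varepsilon)$, which has the law of $\mu$ and for which the initial term in the lemma is negligible. We obtain
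$$\Phi_{x(s_1)}=e^{im-V+W}+O_*(1/N),\qquad\Phi_\mu=e^{im'-V}+O_*(1/N). \tag{5.5}$$
Here $m$ and $m'$ are deterministic real linear combinations of the $d_n$. All of $m,m',V,W$ are $O_*(1)$ in $C^{10}$ and vanish on the diagonal.

The errors in (5.5) hold in $C^{10}$. To see this, note that replacing a mode vector $a$ by $a'$ changes the exponential by $O_*\big((1+\|a\|+\|a'\|)^{10}\|a-a'\|\big)$ in that norm, and apply Cauchy–Schwarz.

**Step 5: dividing the characteristic functions.** We would like to take $G=\Phi_{x(s_1)}/\Phi_\mu$. However, $\Phi_\mu$ can be extremely small near the spectral edges or when $t\gg N$. The following pointwise bound, with an absolute constant $C$, removes this difficulty:
$$W\le C\varepsilon V+1. \tag{5.6}$$

For $u=2\cos\alpha$ and every $k$, we have $e_n(u)-2\cos(k\alpha)e_{n+k}(u)+e_{n+2k}(u)=0$. Composing the recurrences for $u$ and $u'$ gives $|d_n|\le15\max_{1\le i\le4}|d_{n+ik}|$. Squaring and averaging over $Q<k\le2Q$ yields
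$$\max_{n\le Q}d_n^2\lesssim\sum_{Q<n\le9Q}\frac{d_n^2}n .$$
Let $L_1=\lceil N^{2\delta}\rceil$ and $d=\max_{n\le L_1}|d_n|$. Summing over $Q=9^iL_1\le N^\varepsilon/9$ gives $V\gtrsim\tau^2d^2\varepsilon\log N$. In $W$, the terms with $n>L_1$ carry a factor $e^{-N^\delta}$. Hence $W\le C\tau^2d^2\delta\log N+1$. Since $\delta=\varepsilon^2$, this proves (5.6).

Let $\chi$ be smooth, equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. Set
$$G=e^{i(m-m')+W}\,\chi(V/\log N).$$
Then $G(u,u)=1$. By (5.6), $e^W=O_*(1)$ on the support of $G$, so $\|G\|_{C^{10}}=O_*(1)$. Where $\chi(V/\log N)\ne1$, (5.6) gives $V-W\ge\log N-1$. Hence, by (5.5),
$$\|\Phi_{x(s_1)}-\Phi_\mu G\|_{C^{10}}=O_*(1/N).$$
The Markov property, stationarity, (5.3) and (5.4) now give the following chain, where each $\approx$ has error $O_*(\Delta t)$:
$$\mathbb E|Y_{x(s_*)}(1)|^2\approx\mathcal C_Z(\Phi_{x(s_1)})\approx\mathcal C_Z(\Phi_\mu G)\approx\mathcal C_{Y_\mu}(G)\approx\Sigma(t).$$

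For the mean, repeat Steps 3–5 in one variable, with $\mathbb EY(G)$ in place of $\mathcal C_Y(G)$ and with $d_n=e_n(u)$. The proof of (5.6) is unchanged. The errors are now $O_*(\Delta\sqrt t)$, and the chain ends with $\mathbb EY_\mu(G)=O_*(\Delta\sqrt t)$ by Proposition 3. ∎

We now fix $\varepsilon<c_0/10$ so small that the preceding arguments apply and the factors $O_*(\Delta)$ in Proposition 6 are at most $N^{-c_0/2}$.

## 6. The iterated expansion and the proof of Theorem 1

Assume $N^{\mathfrak a}\le t\le N^{1+\delta/5}$, and put $\omega=1+t/N$. Let $X=\operatorname{Tr}e^{itH}-N\hat\rho(t)$. Let $F$ be either of the functions
$$X/\sqrt t,\qquad(|X|^2-\Sigma(t))/t .$$
We will show that $\mathbb EF(H)=O(N^{-c_0/4})$.

Write $\partial^\alpha$ for derivatives in the coordinates. By Duhamel's formula, $|\partial^\alpha F|\le N^{C_\alpha}$ everywhere. So we may discard the complement of any event that holds w.o.p.

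### Crude bounds

Let $\mathcal P_{k,\xi}$ be the set of matrices in our symmetry class with at most $k$ nonzero coordinates, each of modulus at most $N^{-\xi}/\omega$.

**Lemma 7.** Fix $k,m\in\mathbb N$ and $\xi>0$. For any generalized Wigner matrix $H$, the following hold w.o.p., simultaneously for all $D\in\mathcal P_{k,\xi}$:

1. the spectrum of $H+D$ lies in $\mathcal G_0$;
2. $|\partial^\alpha F(H+D)|\le N^3\omega^{|\alpha|}$ for $|\alpha|\le m$.

*Proof.* Apply (I) with an exponent $\xi'$ that is small in terms of $\xi$, $m$ and $\varepsilon$. If $z$ is at distance at least $1/(N\omega)$ from the spectrum of $H$, then
$$\max_{i,j}|(H-z)^{-1}_{ij}|\le N^{\xi'-1}\sum_l|\lambda_l-z|^{-1}\le N^{3\xi'}\omega .$$
The matrix $D$ is supported on at most $2k$ indices, and $3\xi'<\xi$. A Neumann series on those indices shows that $H+D-z$ is invertible, and that the entries of its inverse are at most $2N^{3\xi'}\omega$.

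In particular, $H+D$ has no eigenvalue of modulus at least $2+N^{-1/2}$. This controls its $2k$ extreme eigenvalues at each end from outside. Since $D$ has rank at most $2k$, interlacing and rigidity now give (1).

For (2), write
$$\operatorname{Tr}e^{it(H+D)}=-\frac1{2\pi i}\oint e^{itz}\operatorname{Tr}(H+D-z)^{-1}dz$$
over the rectangle with corners $\pm3\pm i/(N\omega)$. On this contour $|e^{itz}|\le e$. Differentiating gives $|\partial^\alpha X|\le C_\alpha N(N^{3\xi'}\omega)^{|\alpha|+1}$, and (2) follows from the Leibniz rule. ∎

### A Gaussian-divisible approximation

We match moments as in [TV, EYY1]. For a coordinate $h_p$ with moments $\mathsf m_2,\mathsf m_3,\mathsf m_4$, put
$$\mathsf m_2'=\mathsf m_2-(1-e^{-s_*})\mathbb E\Gamma_p^2=\mathsf m_2(1+O(s_*)).$$
Choose $A,B>0$ with
$$A-B=\mathsf m_3/\mathsf m_2',\qquad AB=\mathsf m_4/\mathsf m_2-\mathsf m_3^2/\mathsf m_2^2 .$$
Cauchy–Schwarz gives $AB\ge\mathsf m_2\ge\mathsf m_2'$. Also $A,B=O(N^{-1/2})$.

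Let $h_p'$ take the values $A$ and $-B$ with probabilities $\frac{\mathsf m_2'}{A(A+B)}$ and $\frac{\mathsf m_2'}{B(A+B)}$, and the value $0$ otherwise. Its first four moments are $0$, $\mathsf m_2'$, $\mathsf m_3$ and $\mathsf m_4+O(s_*N^{-2})$.

The matrix $H'$ with independent coordinates $e^{s_*/2}h'_p$ is a generalized Wigner matrix. So is
$$\tilde H=e^{-s_*/2}H'+\sqrt{1-e^{-s_*}}\,\Gamma ,$$
which we take independent of $H$. The coordinates of $\tilde H$ and $H$ have the same first three moments, and their fourth moments differ by $O(N^{-2-\delta})$.

**Lemma 8.** For every fixed $k\ge1$, all large $N$ and all $|\alpha|\le k$,
$$|\mathbb E\,\partial^\alpha F(\tilde H)|\le N^{-c_0/4}\omega^{|\alpha|}.$$

*Proof.* Let $\xi=c_0/(8k)$, and let $D\in\mathcal P_{k,\xi}$ be deterministic. The spectrum of $\tilde H+D$ has the law of DBM at time $s_*$, started from the spectrum of $H'+e^{s_*/2}D$. This initial condition lies in $\mathcal G_0$ w.o.p., by Lemma 7(1). Proposition 6 therefore gives
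$$|\mathbb EF(\tilde H+D)|\le2N^{-c_0/2}.$$

Let $D(\theta)$ have the values $\theta_iN^{-\xi}/\omega$, with $|\theta_i|\le1$, in the coordinates occurring in $\alpha$, and zeros elsewhere. Put $f(\theta)=\mathbb EF(\tilde H+D(\theta))$, and fix $m\ge4/\xi$. By Lemma 7(2), the derivatives of $f$ of order $m$ are $O(N^{3-m\xi})=O(1/N)$.

The Taylor polynomial of $f$ of degree $m-1$ is therefore $O(N^{-c_0/2})$ on the cube. Norms on a finite-dimensional space are equivalent, so its coefficients are also $O(N^{-c_0/2})$. Undoing the scaling gives $|\mathbb E\partial^\alpha F(\tilde H)|\le C_kN^{k\xi-c_0/2}\omega^{|\alpha|}$. ∎

### The closed hierarchy

Enumerate the coordinates; there are at most $N^2$ of them. Let $H^{(i)}$ take its first $i$ coordinates from $H$ and the others from $\tilde H$. These are generalized Wigner matrices with uniform constants. Define
$$\Lambda_k=\max_i\max_{|\alpha|\le k}\ \omega^{-|\alpha|}\,\big|\mathbb E\,\partial^\alpha F(H^{(i)})\big| .$$
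Lemma 7 gives $\Lambda_k\le2N^3$ for every fixed $k$.

Fix $i$ and $\alpha$. Let $h$ and $\tilde h$ be the $i$-th coordinates of $H$ and $\tilde H$, and let $\operatorname{cum}_m$ denote the $m$-th cumulant. Define $\mathfrak c_m$ by the identity of formal power series
$$\sum_{m\ge0}\mathfrak c_mz^m=\frac{\mathbb Ee^{zh}}{\mathbb Ee^{z\tilde h}}=\exp\sum_{m\ge4}\frac{\operatorname{cum}_m(h)-\operatorname{cum}_m(\tilde h)}{m!}\,z^m .$$
Then
$$\mathfrak c_0=1,\qquad \mathfrak c_1=\mathfrak c_2=\mathfrak c_3=0,\qquad \mathfrak c_4=O(N^{-2-\delta}),\qquad \mathfrak c_m=O(N^{-m/2}).$$
Comparing coefficients shows that $\mathbb EP(h)=\sum_{m\le14}\mathfrak c_m\mathbb EP^{(m)}(\tilde h)$ for every polynomial $P$ of degree at most $14$.

Let $f(\theta)$ be the expectation of $\partial^\alpha F$ at the matrix $H^{(i)}$ with its $i$-th coordinate set to $\theta$. By Lemma 7(2), $|f^{(15)}(\theta)|\le2N^3\omega^{|\alpha|+15}$ for $|\theta|\le N^{-1/4}$. Larger values of $h$ and $\tilde h$ contribute negligibly, by the moment bounds. Applying the polynomial identity to the Taylor polynomial of $f$ gives
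$$\mathbb E\partial^\alpha F(H^{(i)})=\mathbb E\partial^\alpha F(H^{(i-1)})+\sum_{m=4}^{14}\mathfrak c_m\,\mathbb E\,\partial_i^m\partial^\alpha F(H^{(i-1)})+O\big(N^{-9/2}\omega^{|\alpha|+15}\big).$$

Every explicit term on the right is again the expectation of a derivative of $F$, so the expansion closes. Sum over $i$, and use Lemma 8 for $H^{(0)}=\tilde H$. We have $N^{-\delta}\omega^4\le16N^{-\delta/5}$, and $N^{2-m/2}\omega^m\le N^{-1/4}$ for $5\le m\le14$. Hence, for every fixed $k$,
$$\Lambda_k\le2N^{-c_0/4}+CN^{-\delta/5}\Lambda_{k+14}.$$
Iterate this inequality $\lceil20/\delta\rceil$ times, starting from $k=0$, and then use the crude bound $\Lambda_k\le2N^3$. The result is $\Lambda_0=O(N^{-c_0/4})$.

The last hybrid matrix is $H$. Therefore
$$\mathbb EX=O(N^{-c_0/4}\sqrt t),\qquad\mathbb E|X|^2=\Sigma(t)+O(N^{-c_0/4}t).$$
Since $t\lesssim N^{\delta/5}\Sigma(t)$ and $\delta<c_0/10$, Theorem 1 follows with $c=\delta/5$. ∎
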